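\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\makeatletter
\renewcommand{\@seccntformat}[1]{\bf \S{\csname the#1\endcsname\enspace}}
\makeatother
\numberwithin{equation}{section}
\newcommand{\E}{{\mathcal E}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Functional Equations and Euler Factors\\ at Almost All Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

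An Euler product builds a Dirichlet series one prime at a time. A functional equation, by way of the Mellin transform, is a summation formula which ties all of its coefficients together. Converse theorems assert that only automorphic forms can reconcile the two. Miller and Schmid proved such theorems by means of periodic distributions, for $GL(2)$ from a single functional equation \cite{MS1}, and for $GL(3)$ from the functional equations of the twists by Dirichlet characters \cite{MS2}. In this paper we ask how much these functional equations say about the Euler factors in higher degree. We find that they say nothing about almost all of them.

A heuristic count shows what to expect. Let $F(s)=\sum_{n\geq1}a_nn^{-s}$, and let $\chi$ be a primitive character of conductor $q$. A functional equation of degree $d$ has the shape
\begin{equation}\label{fe}
\begin{aligned}
\Lambda(s,\chi)\ &=\ \omega_\chi\,\overline{\Lambda(1-\bar s,\chi)}\,,\\
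\text{with}\quad \Lambda(s,\chi)\ &=\ (Nq^d)^{s/2}\,\gamma_\chi(s)\,{\sum}_{n\geq1}\,a_n\,\chi(n)\,n^{-s}.
\end{aligned}
\end{equation}
On each unit interval of heights $t$, it amounts to roughly one linear relation among the $a_n$ with $n\leq(q|t|)^{d/2}$. The coefficients up to $X$ are therefore subject to about $X^{2/d}$ relations if we use only the trivial character, and to about $X^{4/d}$ if we use all characters. Now prescribe the Euler factor $L_p(s)$ of $F$ at every prime outside a set $\E$, so that
\begin{equation}\label{shape}
F(s)\ =\ D(s)\,{\prod}_{p\notin\E}\,L_p(s)\,,
\end{equation}
where $D(s)$ involves only integers composed of primes in $\E$. The relations are linear in the coefficients of $D$, and there can be $X^{1-o(1)}$ of these even if $\E$ has density zero. One may thus hope for solutions when $d>2$, respectively $d>4$, whatever the $L_p$ may be.

Our main result, theorem \ref{main}, confirms this unconditionally. We construct a single set $\E$, containing $O(xe^{-\sqrt{\log x}})$ primes up to $x$, which serves for every choice of Euler factors of the usual size, and for all gamma factors, conductors and root numbers. For every real $d>2$, the untwisted functional equation has an infinite dimensional space of entire solutions of the form (\ref{shape}), satisfying the Ramanujan bound in mean square. For $d\geq3$, they can be made to satisfy the Ramanujan bound itself if the $L_p$ do. For $d>4$, the functional equations of \emph{all} the twists can be imposed simultaneously. In particular, a cuspidal $L$-function on $GL(3)$ is not characterized by its functional equation and its Euler factors at a set of primes of density one. On $GL(n)$, $n\geq5$, it is not characterized by these data even when all Dirichlet twists are added.

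The condition $d>2$ is best possible, since in degree two and conductor one the solutions are modular forms \cite{Hecke}. Hecke also found infinitely many independent solutions for $N>4$, but those carry no prescribed Euler factors, and in degree two the Euler factors are decisive. Conrey and Farmer \cite{CF} used them in place of Weil's twists \cite{Weil} at small levels, and Booker, Lee and Zubrilina \cite{BLZ}, guided by a count like the one above, proved that only finitely many Euler products of given growth occur at any level. Twists by characters suffice for the converse theorem on $GL(3)$ \cite{JPSS}, and Cogdell and Piatetski-Shapiro \cite{CPS} conjectured that they suffice on $GL(n)$. Our theorem shows that for $n\geq5$ nothing of the kind survives when the Euler product is known at almost all primes only. We stress that $D(s)$ need not be an Euler product. We therefore settle neither that conjecture nor the degree conjecture for the Selberg class proper. Nor do we prove anything about the twisted problem for $d\leq4$.

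The solutions come, by duality, from a sampling inequality for test functions. Kulikov, Nazarov and Sodin \cite{KNS} produced crystalline measures for the Fourier transform in this way, following the work of Radchenko and Viazovska \cite{RV}. Here the inequality must accommodate an infinite family of characters, and a product $\prod L_p(s)$ about which nothing is known to the left of $\Re s=1$. The sample points must also lie in a thin multiplicative semigroup. We state the theorem and introduce the test functions in the next section. The set $\E$ is chosen at random in section \ref{thinsec}, where we prove a lower bound of large sieve type on the integers it generates. The sampling inequality is established in mean square in section \ref{samplesec}, and in the $L^1$ form needed for the Ramanujan bound in section \ref{pointsec}. Section \ref{dualsec} contains the duality argument, and the final section the applications.

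\section{Definitions and basic properties}\label{defsec}

A \emph{gamma factor} of degree $d$ is a function $\gamma(s)=Q^s\prod_j\Gamma(\lambda_js+\mu_j)$, with $Q>0$, $\lambda_j>0$, $2\sum\lambda_j=d$, and $\Re\mu_j>-\lambda_j/2$. Its poles lie to the left of the critical line. By Stirling's formula, there is a real number $b$ such that
\begin{equation}\label{stirling}
|\gamma(\alpha+it)|\ \asymp\ (1+|t|)^{b+d\alpha/2}\,e^{-\pi d|t|/4}\qquad(\,1/2\leq\alpha\leq2\,)\,.
\end{equation}
A \emph{system of functional equations} of degree $d$ consists of a real number $N\geq1$, a set $\X$ of primitive Dirichlet characters, and for each $\chi\in\X$ a number $\omega_\chi$ of modulus one and a gamma factor $\gamma_\chi$ of degree $d$. The $\gamma_\chi$ are to be taken from a finite list. The letter $q$ always denotes the conductor of $\chi$. A Dirichlet series is \emph{nice} for the system if, for each $\chi\in\X$, the function $\Lambda(s,\chi)$ extends to an entire function, bounded in vertical strips, which satisfies (\ref{fe}).

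\begin{definition}\label{admissible}
A series $L(s)=\sum b_nn^{-s}$ with $b_1=1$ is admissible if, for every $\sigma>1$, both $\sum|b_n|^2n^{-\sigma}$ and $\sum|b'_n|\,n^{-\sigma}$ converge, where $1/L(s)=\sum b_n'n^{-s}$.
\end{definition}

By the Cauchy--Schwarz inequality, $L(s)$ then converges absolutely for $\Re s>1$. The case of interest is $L=\prod_{p\notin\E}L_p$, though multiplicativity plays no role in the proofs. Given a set of primes $\E$, we let $\NN$ denote the set of positive integers all of whose prime factors lie in $\E$.

\begin{thm}\label{main}
There exists a set of primes $\E$, with
\[
\#\{\,p\in\E\mid p\leq x\,\}\ =\ O\bigl(x\,e^{-\sqrt{\log x}}\bigr)\,,
\]
such that the following holds for every admissible $L(s)$ and every system of functional equations of degree $d$.\newline
{\rm a)} Suppose that $\X=\{1\}$ and $d>2$, or that $\X$ is arbitrary and $d>4$. The series $D(s)=\sum_{n\in\NN}c_nn^{-s}$ for which $L(s)D(s)$ is nice, and for which $\sum|c_n|^2n^{-\sigma}<\infty$ whenever $\sigma>1$, form a real vector space of infinite dimension.\newline
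{\rm b)} Suppose that $\X=\{1\}$, $d\geq3$, and $b_n=O(n^\eps)$ for every $\eps>0$. Then those $D(s)$ in {\rm a)} with $c_n=O(n^\eps)$ for every $\eps>0$ still form a space of infinite dimension.\newline
{\rm c)} Each of these spaces contains a series with $c_1=1$, once $N$ exceeds a bound which depends only on $L$ and on the list of gamma factors.
\end{thm}

The divisor bound shows that the coefficients of $F=LD$ obey the same estimates as the $c_n$.

We shall treat the various cases together. Put $\kappa=1$ if $\X=\{1\}$ and $\kappa=2$ otherwise, so that always $d>2\kappa$. Put $r=2$ in the situation of a), and $r=1$ in that of b). Implied constants may depend on $L$, on $\E$, on the list of gamma factors, and on exponents such as $\sigma$ and $\eps$. They never depend on $N$, $\chi$ or $\omega_\chi$. We write
\[
Mf(s)=\int_0^\infty f(x)\,x^{s}\,\frac{dx}x\,,\qquad \Delta_\chi(s)=\omega_\chi^{-1/2}\,(Nq^d)^{s/2}\,\gamma_\chi(s)\,,
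\]
and for a family $f=(f_\chi)_{\chi\in\X}$ of functions on $(0,\infty)$,
\[
\|f\|_\sigma\ =\ \Bigl(\,{\sum}_\chi\int_0^\infty|x^\sigma f_\chi(x)|^r\,\frac{dx}x\Bigr)^{1/r}.
\]

\begin{definition}\label{testdef}
For $1<\sigma\leq2$, $\T_\sigma$ is the real vector space of families $f$ such that $\|f\|_\sigma<\infty$, each $x^{1/2}f_\chi$ lies in $L^2(dx/x)$, and each $\Phi_\chi=Mf_\chi/\Delta_\chi$ is real almost everywhere on the critical line.
\end{definition}

The reality condition converts decay of $f$ at infinity into smoothness.

\begin{lem}\label{reflect}
If $f\in\T_\sigma$, each $\Phi_\chi$ extends holomorphically to the strip $1-\sigma<\Re s<\sigma$, and $\Phi_\chi(s)=\overline{\Phi_\chi(1-\bar s)}$.\newline
{\rm a)} If $r=2$ and $1/2\leq\alpha\leq\sigma$,
\[
{\sum}_\chi\int\bigl(Nq^d(1+|t|)^d\bigr)^{\sigma-\alpha}\,|Mf_\chi(\alpha+it)|^2\,dt\ \ll\ \|f\|_\sigma^2\,.
\]
{\rm b)} If $r=1$, then $\Phi=\Phi_1$ is continuous on the closed strip, and satisfies $|\Phi(\alpha+it)|\ll\|f\|_\sigma\,|\Delta_1(\sigma+it)|^{-1}$ there.
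\end{lem}

\begin{proof}
Fix $\chi$, take $b$ from (\ref{stirling}), and set
\[
h(s)\ =\ \bigl(100-(s-\tfrac12)^2\bigr)^{b/2+d\sigma/4}\,\bigl(\cos\tfrac\pi{20}(s-\tfrac12)\bigr)^{-5d}.
\]
On the strip $|\Re s-1/2|\leq2$ this function is holomorphic, with $|h(\alpha+it)|\asymp|\gamma_\chi(\sigma+it)|$, and it is real on the critical line. For $0<\tau<1$ consider
\[
\Psi_\tau(s)\ =\ (Nq^d)^{\sigma/2}\,h(s)\,e^{\tau(s-1/2)^2}\,\Phi_\chi(s)\,.
\]
Splitting $f_\chi$ at $x=1$, one sees that $Mf_\chi$ is the sum of an $H^2$ function and a bounded function on the strip $1/2<\Re s<\sigma$. Hence $\Psi_\tau$ belongs to $H^2$ of that strip. By the Paley--Wiener theorem, $\Psi_\tau(s)=\int\psi(u)e^{(s-1/2)u}du$, with $\psi$ and $e^{(\sigma-1/2)u}\psi$ square integrable. Since $\Psi_\tau$ is real on the critical line, $\psi(-u)=\overline{\psi(u)}$. This gives the extension and the symmetry, and also
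\[
\int|\Psi_\tau(\alpha+it)|^2\,dt\ =\ 2\pi\int|\psi(u)|^2\cosh\bigl((2\alpha-1)u\bigr)\,du\,,
\]
which increases with $\alpha\geq1/2$. On the line $\Re s=\sigma$ we have $|\Psi_\tau|\ll|Mf_\chi|$. Letting $\tau\to0$ and using (\ref{stirling}), we obtain a).

If $r=1$, $Mf$ is bounded and continuous for $3/4\leq\Re s\leq\sigma$. Thus $\Psi_\tau$ is bounded and continuous on the whole closed strip, and is $O(\|f\|_\sigma)$ on both edges. The three lines theorem implies b).
\end{proof}

\begin{lem}\label{compact}
$\T_\sigma$ is a Banach space. For $\sigma<\sigma'$, the inclusion $\T_{\sigma'}\subset\T_\sigma$ is compact, of norm $O(N^{-(\sigma'-\sigma)/2})$.
\end{lem}

\begin{proof}
On the critical line, lemma \ref{reflect} gives
\begin{equation}\label{critical}
{\sum}_\chi\int\bigl(q(1+|t|)\bigr)^{1/2}\,|Mf_\chi(\tfrac12+it)|^2\,dt\ \ll\ N^{1/2-\sigma}\,\|f\|_\sigma^2\,;
\end{equation}
for $r=1$ this uses $d(\sigma-1/2)>3/2$. Completeness follows. Now suppose $\|f\|_{\sigma'}=1$. The range $x\geq x_1$ contributes at most $x_1^{\sigma-\sigma'}$ to $\|f\|_\sigma$. By (\ref{critical}), with $\sigma'$ in place of $\sigma$, the range $x\leq x_1$ contributes $O(x_1^{\sigma-1/2}N^{(1/2-\sigma')/2})$. The choice $x_1=\sqrt N$ bounds the norm of the inclusion. The same estimates show that very large and very small $x$ contribute uniformly little. On the remaining range, (\ref{critical}) disposes of large $q$, and yields compactness by Rellich's theorem.
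\end{proof}

For a positive integer $n$ we set $f(n)=\sum_\chi\chi(n)f_\chi(n)$. We shall see that this has meaning for every $f\in\T_\sigma$. The next lemma uses only families with a single nonzero component, which is smooth.

\begin{lem}\label{criterion}
Let $F(s)=\sum a_nn^{-s}$ converge absolutely for $\Re s>1$. If $\Im\sum_na_nf(n)=0$ for all $f\in\T_2$, then $F$ is nice.
\end{lem}

\begin{proof}
Fix $\chi$, write $\Lambda^*(s)=\omega_\chi^{-1/2}\Lambda(s,\chi)$, and put
\[
\theta(y)\ =\ \frac1{2\pi i}\int_{\Re s=2}\Lambda^*(s)\,e^{(s-1/2)^2}\,y^{1/2-s}\,ds\,.
\]
For $y>0$ and complex $c$, the function $\Phi_\chi(s)=e^{(s-1/2)^2}(c\,y^{1/2-s}+\bar c\,y^{s-1/2})$ defines an element of $\T_2$, for which $\sum a_nf(n)=c\,\theta(y)+\bar c\,\theta(1/y)$. Taking $c=1$ and $c=i$, we find $\theta(1/y)=\overline{\theta(y)}$. A contour shift shows that $\theta$ decays faster than any power of $y$ at $\infty$, so the same is true at $0$. Consequently $\Lambda^*(s)e^{(s-1/2)^2}=M\theta(s-1/2)$ is entire, bounded in vertical strips, and real on the critical line. This gives (\ref{fe}). Since $\Lambda^*$ is bounded on each vertical line with $|\Re s-1/2|\geq3/2$, the Phragm\'en--Lindel\"of principle bounds it in vertical strips.
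\end{proof}

\section{A thin set of primes}\label{thinsec}

We consider arrays $u=(u_{\chi\nu})$, indexed by $\nu\in\Z$ and by primitive characters $\chi$, with $\chi=1$ only if $\kappa=1$. The \emph{size} of an index is $R=q(1+|\nu|)$. There are $O(T^\kappa\log2T)$ indices of size at most $T$. An array determines functions and a sequence,
\[
u_\chi(x)={\sum}_\nu\,u_{\chi\nu}\,x^{i\nu}\,,\qquad u(n)={\sum}_\chi\,\chi(n)\,u_\chi(n)\,,
\]
and $\|u\|$ denotes its $\ell^2$ norm. The hybrid large sieve \cite{Gal}, in its discrete form \cite[chapter 7]{Mont}, asserts that
\[
\sum_{q\leq Q}\ \sum_{\chi\ \text{primitive}}\ \sum_{|\nu|\leq H}\Bigl|\sum_{n\leq Y}v(n)\chi(n)n^{i\nu}\Bigr|^2\ \ll\ (Q^2H+Y)\log2Y\sum_{n\leq Y}|v(n)|^2
\]
for $Q,H,Y\geq1$. The region $R\leq T$ is covered by $O(\log2T)$ such boxes, each with $Q^2H\ll T^\kappa$. By duality, if $u$ is supported on $R\leq T$,
\begin{equation}\label{largesieve}
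{\sum}_{n\leq4Y}\,|u(n)|^2\ \ll\ (YT)^\eps\,(Y+T^\kappa)\,\|u\|^2\qquad(\,Y,T\geq1\,)\,.
\end{equation}
We need an inequality in the opposite direction. Let $\NN'$ denote the set of odd elements of $\NN$.

\begin{prop}\label{thin}
There is a set of primes $\E$, containing $2$ and as thin as in theorem \ref{main}, with the following property. For $\kappa=1,2$ and each $\eta>0$ there exists $\beta>0$ such that, whenever $X=2^j\geq1$ and $u$ is supported on $R\leq X^{1/\kappa-\eta}$,
\[
{\sum}_\chi\int_{X/2}^{2X}|u_\chi(x)|^2\,\frac{dx}x\ \ll\ X^\eps\sum_{\substack{n\in\NN'\\X/4\leq n\leq4X}}\frac{|u(n)|^2}n\ +\ X^{-2\beta}\,\|u\|^2.
\]
\end{prop}

\begin{proof}
For odd primes $p$, let $\xi_p\in\{0,1\}$ be independent random variables of mean $\pi_p=e^{-2\sqrt{\log p}}$, and let $\E=\{2\}\cup\{p\mid\xi_p=1\}$. Markov's inequality and the Borel--Cantelli lemma, applied along the powers of two, show that $\E$ is almost surely thin enough. It suffices to prove that the inequality holds almost surely for one small rational $\eta$ and all large $X$, since for bounded $X$ the last term dominates the left hand side.

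Choose a smooth function $V$ with $0\leq V\leq1$, supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$. For a weight $w$ on the integers, define Hermitian forms in $u$,
\[
H[w]={\sum}_n\,w(n)\,V(n/X)\,\frac{|u(n)|^2}n\,,\qquad J_\chi=\int V(x/X)\,|u_\chi(x)|^2\,\frac{dx}x\,.
\]
Any two of our indices satisfy $qq'(1+|\nu-\nu'|)\leq2X^{1-\eta}$. Let $m\leq X^{\eta/2}$. We expand the square in $H[1_{m|n}]$, write $n=mk$, and apply Poisson summation in $k$ modulo $qq'$. The nonzero frequencies contribute less than any power of $X$. Distinct primitive characters are orthogonal, so
\begin{equation}\label{level}
H[1_{m|n}]\ =\ \frac1m\,{\sum}_{\chi,\ (q,m)=1}\,\frac{\varphi(q)}q\,J_\chi\ +\ O(X^{-2}\|u\|^2)\,.
\end{equation}
Put $z=X^{\eta/s_0}$, with $s_0$ a large absolute constant, and let $w_0$ be the characteristic function of the integers with no prime factor less than $z$. The fundamental lemma of the sieve \cite[lemma 6.3]{IK} provides numbers $\rho_m\in[-1,1]$, supported on $m\leq X^{\eta/2}$, such that $\sum_{m|n}\rho_m\leq w_0(n)$ for all $n$, and
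\[
{\sum}_{(m,q)=1}\,\frac{\rho_m}m\ \geq\ \frac12\,{\prod}_{p<z}\Bigl(1-\frac1p\Bigr)\qquad\text{for all } q\,.
\]
Together with (\ref{level}), this implies
\begin{equation}\label{rough}
{\sum}_\chi\,J_\chi\ \ll\ (\log X)^2\bigl(H[w_0]+X^{-1}\|u\|^2\bigr)\,.
\end{equation}

The random weight $w(n)=w_0(n)\prod_{p|n}\xi_p/\pi_p$ has mean $w_0(n)$ and is supported on $\NN'$. An integer $n\leq4X$ with $w_0(n)=1$ has $O_\eta(1)$ prime factors, so $w(n)\leq B$ for some nonrandom $B=X^{o(1)}$. We now view the forms as matrices, of dimension at most $X$. For $z\leq p\leq4X$, let $S_p=H[w_01_{p|n}]$. Writing $n=pk$ and applying (\ref{largesieve}) to the sum over $k$, we get
\[
\|S_p\|\ \ll\ X^\eps\,(p^{-1}+X^{-\eta})\ \ll\ X^\eps z^{-1}\,,\qquad\bigl\|\,{\textstyle\sum_p}S_p\bigr\|\ \ll\ \|H[1]\|\ \ll\ X^\eps.
\]
Changing $\xi_p$ from $0$ to $1$ changes $H[w]$ by a matrix $S$ with $0\leq S\leq BS_p$. Hence $S^2\leq\|S\|\,S\leq A_p^2$, where $A_p^2=B^2\|S_p\|\,S_p$. For large $X$, the number $v=\|\sum_pA_p^2\|$ is at most $z^{-3/4}$.

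The matrix bounded differences inequality \cite[corollary 7.5]{Tropp} applies to a Hermitian matrix depending on independent variables, such that the square of the change caused by the $p$-th variable is at most a fixed matrix $A_p^2$. It bounds the probability of a deviation from the mean of norm at least $y$ by twice the dimension times $e^{-y^2/8v}$. Therefore
\[
\operatorname{Prob}\bigl(\,\|H[w]-H[w_0]\|\geq z^{-1/4}\,\bigr)\ \leq\ 2X\exp(-z^{1/4}/8)\,.
\]
This is summable over $X=2^j$. Almost surely, then, we have $H[w_0]\leq B\,H[1_{\NN'}]+z^{-1/4}\|u\|^2$ for all large $X$ and all $u$. In view of (\ref{rough}), the proposition holds with $X^{2\beta}=z^{1/5}$.
\end{proof}

We fix such a set $\E$ for the rest of the paper.

\begin{cor}\label{gaps}
Every $x\geq1$ lies within $O(x^\eps)$ of an element of $\NN'$.
\end{cor}

\begin{proof}
Given a large number $x_0$, choose $X=2^j$ with $X/\sqrt2\leq x_0\leq\sqrt2X$. Take $\kappa=1$, $T=X^{1-\eta}/2$, and $u_{1\nu}=\psi(\nu/T)\,x_0^{-i\nu}$, where $\psi\neq0$ is smooth and supported in $[-1,1]$. Then $\|u\|^2\asymp T$. By Poisson summation, $u_1(x)\ll T(1+T|\log(x/x_0)|)^{-A}$ on $|\log(x/x_0)|\leq\pi$, for every $A$. The left hand side in proposition \ref{thin} is thus $\asymp T$. If no element of $\NN'$ were within $X^{2\eta}$ of $x_0$, the right hand side would be $o(T)$.
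\end{proof}

\section{The sampling inequality}\label{samplesec}

To $f\in\T_\sigma$ we attach a family $g$ and a sequence $G$,
\[
g_\chi(x)={\sum}_m\,b_m\,\chi(m)\,f_\chi(mx)\,,\qquad G(n)={\sum}_m\,b_m\,f(mn)\,.
\]
Formally, $\sum c_nG(n)=\sum a_nf(n)$ when $F=LD$. The first series converges in the norm $\|\ \|_\sigma$, and it is inverted by the series with coefficients $b_m'\chi(m)$. By admissibility,
\begin{equation}\label{invert}
\|g\|_\sigma\ll\|f\|_\sigma\,,\qquad\|f\|_\alpha\ll\|g\|_\alpha\quad(\,\alpha\geq\sigma\,)\,.
\end{equation}
For a sequence $v$, we set $\|v\|_\alpha=(\sum_{n\in\NN'}|n^\alpha v(n)|^r/n)^{1/r}$. Note that this norm involves only the points of $\NN'$. We also use local norms of families and of sequences,
\[
|f|_Y=\Bigl(\,{\sum}_\chi\int_{Y/2}^{2Y}|f_\chi(x)|^r\,\frac{dx}x\Bigr)^{1/r},\qquad[v]_Y=\Bigl(\,\sum_{Y/4\leq n\leq4Y}\frac{|v(n)|^r}n\Bigr)^{1/r},
\]
and we write $[v]'_Y$ when the last sum is restricted to $\NN'$.

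\begin{prop}\label{sampling}
There is an increasing continuous function $\delta=\delta(\sigma)$, from $(1,5/4]$ to $(0,1/8]$, such that every $f\in\T_\sigma$ has the following properties.\newline
{\rm a)} The $f_\chi$ are continuous for $x\geq1/4$, and the series for $f(n)$ and $G(n)$ converge absolutely. Moreover $[\,\sum_m|b_mf(m\,\cdot\,)|\,]_X\ll X^{\eps-\sigma}\|f\|_\sigma$ for $X\geq1$.\newline
{\rm b)} If $\|G\|_{\sigma+2\delta}$ is finite, then $f\in\T_{\sigma+\delta}$, and
\[
\|f\|_{\sigma+\delta}\ \ll\ \|G\|_{\sigma+2\delta}+\|f\|_\sigma\,.
\]
\end{prop}

The proof occupies this section and the next. We normalize $\|f\|_\sigma=1$, and begin with two reductions which apply to both values of $r$.

\begin{lem}\label{dilate}
Let $\alpha>1$. If $[v]_Y\ll Y^{-\alpha}$ for $Y\geq1$, then for $X,Z\geq1$,
\[
\Bigl[\,{\sum}_{m\geq Z}\,|b_m\,v(m\,\cdot\,)|\,\Bigr]_X\ \ll\ X^{\eps-\alpha}\,Z^{1+\eps-\alpha}.
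\]
\end{lem}

\begin{proof}
It suffices to treat $Z\leq m<2Z$. For $r=2$, the Cauchy--Schwarz inequality and the bound $\sum|b_m|^2\ll Z^{1+\eps}$ majorize the square of the left hand side by
\[
Z^{1+\eps}\,{\sum}_{m,n}\,\frac{|v(mn)|^2}n\ \ll\ Z^{2}\,(ZX)^{2\eps}\,{\sum}_{k\asymp ZX}\,\frac{|v(k)|^2}k\,;
\]
the second step uses the divisor bound. For $r=1$ one argues in the same way, with $b_m\ll m^\eps$ in place of Cauchy--Schwarz.
\end{proof}

Thus the estimate in a) will follow from
\begin{equation}\label{goal1}
[f]_Y\ \ll\ Y^{\eps-\sigma}\qquad(\,Y\geq1\,)\,.
\end{equation}
As for b), it is enough to show that
\begin{equation}\label{goal2}
|g|_X\ \ll\ X^{\delta/2}\,[G]'_X+X^{-\sigma-3\delta/2}\qquad(\,X=2^j\geq1\,)\,.
\end{equation}
Indeed, $[G]'_X\ll X^{-\sigma-2\delta}\|G\|_{\sigma+2\delta}$. Summation over $j$ then bounds the part of $\|g\|_{\sigma+\delta}$ which comes from $x\geq1$. The first inequality in (\ref{invert}) takes care of $x\leq1$, and the second passes from $g$ to $f$.

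For the remainder of this section, $r=2$. Choose a smooth function $U$, supported in $[1/8,8]$ and equal to $1$ on $[1/4,4]$. For real $Y\geq1$, let $u^Y_{\chi\nu}$ be the coefficients in the Fourier expansion
\[
U(x/Y)\,f_\chi(x)\ =\ {\sum}_\nu\,u^Y_{\chi\nu}\,x^{i\nu}\qquad(\,|\log(x/Y)|\leq\pi\,)\,.
\]
Lemma \ref{reflect}, with $\alpha=\sigma-1/2$, controls the Sobolev norms of order $d/4$ of the functions $x^\alpha f_\chi$, in the variable $\log x$. Multiplication by the cutoff $U(x/Y)(x/Y)^{-\alpha}$ is bounded on Sobolev spaces, uniformly in $Y$. Combining this with the case $\alpha=\sigma$, we obtain
\begin{equation}\label{coeff}
{\sum}_{\chi,\nu}\,\bigl(1+R^{d/2}/Y\bigr)\,|u^Y_{\chi\nu}|^2\ \ll\ Y^{-2\sigma}.
\end{equation}
Since $d/2>\kappa$, the array $u^Y$ is absolutely summable. This proves the assertions about continuity and about the series for $f(n)$. On the interval $[Y/4,4Y]$ we have $f_\chi=u^Y_\chi$ and $f(n)=u^Y(n)$.

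Let $\eta>0$ be small, and write $u^Y=u^{Y,\flat}+u^{Y,\sharp}$, where the first summand comprises the indices with $R\leq Y^{1/\kappa-2\eta}$. If $T\geq Y^{1/\kappa-2\eta}$, the part of $u^Y$ with $T<R\leq2T$ has $\ell^2$ norm $O(Y^{1/2-\sigma}T^{-d/4})$, by (\ref{coeff}). Also $1+T^\kappa/Y\leq2Y^{2\kappa\eta-1}T^\kappa$. According to (\ref{largesieve}), both local norms of this part are
\[
\ll\ Y^{-\sigma+\kappa\eta+\eps}\ T^{-(d-2\kappa)/4+\eps}.
\]
We sum over dyadic $T$, and fix $\eta$, in terms of $d$ and $\kappa$ only, so small that
\begin{equation}\label{sharp}
|u^{Y,\sharp}|_Y+[u^{Y,\sharp}]_Y\ \ll\ Y^{-\sigma-\eta}.
\end{equation}
Another application of (\ref{largesieve}) gives $[u^{Y,\flat}]_Y\ll Y^{\eps-\sigma}$. This proves (\ref{goal1}).

Next we approximate $g$ and $G$ near $X$ by a single array,
\[
P_{\chi\nu}\ =\ {\sum}_{m\leq X^\eta}\,b_m\,\chi(m)\,m^{i\nu}\,u^{mX,\flat}_{\chi\nu}\,.
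\]
It is supported on $R\leq X^{(1+\eta)(1/\kappa-2\eta)}\leq X^{1/\kappa-\eta}$, and $\|P\|\ll X^{-\sigma}$ by (\ref{coeff}). For $X/4\leq n\leq4X$,
\[
G(n)-P(n)\ =\ {\sum}_{m\leq X^\eta}\,b_m\,u^{mX,\sharp}(mn)\ +\ {\sum}_{m>X^\eta}\,b_m\,f(mn)\,,
\]
and there is an analogous formula for $g_\chi-P_\chi$. Since $[v(m\,\cdot\,)]_X\leq\sqrt m\,[v]_{mX}$, the estimate (\ref{sharp}) shows that the first sum has both local norms $O(X^{-\sigma-\eta/2})$. The second sum has local norms $O(X^{-\sigma-\eta(\sigma-1)+\eps})$. For sequences this follows from lemma \ref{dilate}, and for families from $|f|_{mX}\ll(mX)^{-\sigma}$. Hence
\[
|g-P|_X+[G-P]_X\ \ll\ X^{-\sigma-\eta(\sigma-1)/2}.
\]
Proposition \ref{thin} tells us that $|P|_X\ll X^\eps[P]'_X+X^{-\sigma-\beta}$. Consequently
\[
|g|_X\ \ll\ X^\eps\,[G]'_X+X^{-\sigma-\eta(\sigma-1)/2+\eps}+X^{-\sigma-\beta}.
\]
This implies (\ref{goal2}), with $\delta=(\sigma-1)\min(\eta,\beta)/4$, and completes the proof of proposition \ref{sampling} for $r=2$.

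\section{The case of pointwise bounds}\label{pointsec}

We now suppose that $r=1$, so that $f$ is a single function, $d\geq3$, and $b_m\ll m^\eps$. As before, $\|f\|_\sigma=1$ and $1<\sigma\leq5/4$. We put $\eta=(\sigma-1)/7$ and drop the subscript $\chi$. The point is that $f$ hardly oscillates on intervals of length $x^{2\eta}$.

\begin{lem}\label{osc}
The function $f$ is continuous, and the sequence
\[
\Omega(k)\ =\ \sup\,\{\,|f(x)-f(k)|\ :\ |x-k|\leq k^{2\eta}/2\,\}
\]
satisfies $[\Omega]_Y\ll Y^{-\sigma-\eta}$ for $Y\geq1$.
\end{lem}

\begin{proof}
Let $T=Y^{1-3\eta}$, and write $f=f^\flat+f^\sharp$, where $Mf^\flat(s)=e^{(s/T)^2}Mf(s)$. In the variable $\log x$, $f^\flat$ is the convolution of $f$ with a Gaussian of width $1/T$. Therefore
\begin{equation}\label{flat}
\int_{Y/8}^{8Y}|(f^\flat)'(x)|\,dx\ \ll\ T\,Y^{-\sigma}.
\end{equation}
We express $f^\sharp$ as the inverse Mellin transform, along the critical line, of $(1-e^{(s/T)^2})Mf(s)$. Choose a large constant $t_0$, exceeding the heights of all the poles of $\gamma$. We move the parts of the contour with $|t|\geq t_0$ to the line $\Re s=1-\sigma$, joining them to the critical line by horizontal segments. This is justified by lemma \ref{reflect}, which gives $Mf(\alpha+it)\ll|t|^{-d(\sigma-\alpha)/2}$ for $|t|\geq t_0$. The new integral converges absolutely, so $f$ is continuous. For $x\asymp Y$, the bounded part of the contour contributes $O(Y^{\sigma-1}T^{-2})$.

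On the two half lines, the symmetry of $\Phi$ reads
\[
Mf(s)\ =\ \varrho(s)\int_0^\infty\overline{f(y)}\,y^{1-s}\,\frac{dy}y\,,\qquad\varrho(s)=\Delta(s)\big/\,\overline{\Delta(1-\bar s)}\,.
\]
By Stirling's formula, the modulus of $\varrho(1-\sigma+it)$ is monotone and $O(|t|^{d(1/2-\sigma)})$ for $|t|\geq t_0$, and its argument has second derivative of absolute value $\asymp1/|t|$. On $T'\leq|t|\leq2T'$, the supremum and the total variation of $1-e^{(s/T)^2}$ are $O(\min(1,T'/T)^2)$. Van der Corput's second derivative test gives, uniformly in $x$ and $y$,
\[
\int_{T'\leq|t|\leq2T'}\varrho(s)\,\bigl(1-e^{(s/T)^2}\bigr)\,(xy)^{-it}\,dt\ \ll\ (T')^{1/2+d(1/2-\sigma)}\min(1,T'/T)^2.
\]
Because $d\geq3$, the exponent of $T'$ is at most $2-3\sigma$, which lies strictly between $-2$ and $0$. The sum over dyadic $T'$ is thus $O(T^{2-3\sigma})$. Integration over $y$ supplies the factor $\|f\|_\sigma=1$. For $x\asymp Y$ we conclude that
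\[
f^\sharp(x)\ \ll\ Y^{\sigma-1}\,T^{2-3\sigma}\ \leq\ Y^{1-2\sigma+6\eta}\ =\ Y^{-\sigma-\eta}.
\]
The contribution of $f^\sharp$ to $[\Omega]_Y$ is therefore acceptable. Each point lies in $O(Y^{2\eta})$ of the intervals which define the $\Omega(k)$. By (\ref{flat}), the contribution of $f^\flat$ is $O(Y^{2\eta-1}\,T\,Y^{-\sigma})=O(Y^{-\sigma-\eta})$.
\end{proof}

Since $|f(k)|\leq\Omega(k)+2\int_k^{k+1/2}|f(x)|\,dx$, the lemma implies (\ref{goal1}). In proving (\ref{goal2}) we may assume that $X$ is large. For $X/2\leq x\leq2X$, let $n\in\NN'$ be nearest to $x$. By corollary \ref{gaps}, $|x-n|\ll X^\eps$. In particular, each $n$ arises from a set of $x$ of measure $O(X^\eps)$, and $|mx-mn|\leq(mn)^{2\eta}/2$ whenever $m\leq X^\eta$. For almost all $x$, it follows that
\[
|g(x)|\ \leq\ |G(n)|+\sum_{m\leq X^\eta}|b_m|\,\Omega(mn)+\sum_{m>X^\eta}|b_m|\,\bigl(|f(mn)|+|f(mx)|\bigr)\,.
\]
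We integrate over $x$, and apply lemma \ref{dilate} to the sequences $\Omega$ and $f$:
\[
|g|_X\ \ll\ X^\eps\bigl(\,[G]'_X+X^{-\sigma-\eta}+X^{-\sigma-\eta(\sigma-1)}\bigr)\,.
\]
This implies (\ref{goal2}), with $\delta=\eta(\sigma-1)/2$. The proof of proposition \ref{sampling} is now complete.

\section{Duality}\label{dualsec}

The growth conditions in theorem \ref{main} involve all $\sigma>1$ at once, so we pass to the union $\T=\bigcup_{\sigma>1}\T_\sigma$. Let $\Y_\alpha$ denote the Banach space of sequences $v$ on $\NN'$ with $\|v\|_\alpha<\infty$, and let $\Y=\bigcup_{\alpha>1}\Y_\alpha$. For $f\in\T$, we write $Af$ for the restriction of $G$ to $\NN'$. By part a) of proposition \ref{sampling}, $A$ maps $\T_\sigma$ continuously to $\Y_\alpha$ when $\alpha<\sigma\leq5/4$. Let $K\subset\T$ be the kernel of $A$.

\begin{lem}\label{fredholm}
{\rm a)} $K$ is finite dimensional, and vanishes if $N$ is large.\newline
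{\rm b)} If $f_k\in\T$ and the $Af_k$ are bounded in some $\Y_\alpha$, then after subtraction of suitable elements of $K$, a subsequence of the $f_k$ converges in some $\T_\sigma$.
\end{lem}

\begin{proof}
Given $\alpha>1$, choose $\sigma\in(1,5/4]$ with $\sigma+2\delta(\sigma)\leq\alpha$, and put $\sigma'=\sigma+\delta(\sigma)$. Suppose that $f\in\T_{\sigma_0}$ and $Af\in\Y_\alpha$. As long as $\sigma_0\leq\sigma$, proposition \ref{sampling} allows us to replace $\sigma_0$ by $\sigma_0+\delta(\sigma_0)$. After finitely many steps we reach $\sigma$, and one more step gives
\begin{equation}\label{elliptic}
f\in\T_{\sigma'}\,,\qquad\|f\|_{\sigma'}\ \ll\ \|Af\|_\alpha+\|f\|_\sigma\,.
\end{equation}
On $K$ this says that $\|f\|_{\sigma'}\ll\|f\|_\sigma$, with a constant independent of $N$. Both assertions in a) now follow from lemma \ref{compact}.

For b), it suffices to show that the distance from $f_k$ to $K$ in $\T_{\sigma'}$ is bounded, again by lemma \ref{compact}. Otherwise, rescaling would produce a bounded sequence in $\T_{\sigma'}$, at distance $1$ from $K$, whose image tends to $0$ in $\Y_\alpha$. A subsequence converges in $\T_\sigma$, hence in $\T_{\sigma'}$ by (\ref{elliptic}). Its limit lies in $K$, which is absurd.
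\end{proof}

We can now prove theorem \ref{main}. Let $\mathcal B$ be the real Fr\'echet space of complex sequences $(c_n)_{n\in\NN'}$ such that, for every $\alpha>1$,
\[
{\sum}\,|c_n|^2\,n^{1-2\alpha}<\infty\ \ \text{ if }r=2\,,\qquad c_n=o(n^{\alpha-1})\ \ \text{ if }r=1\,.
\]
The pairing $\Im\sum c_nv(n)$ identifies the dual of $\mathcal B$ with $\Y$. The polars of a basic system of neighborhoods of $0$ are the closed balls in the spaces $\Y_\alpha$, and on these balls the weak$^*$ topology is that of pointwise convergence. According to the Krein--\v Smulian theorem for Fr\'echet spaces \cite[IV.6.4]{Sch}, a subspace of $\Y$ is weak$^*$ closed as soon as its intersection with each of these balls is.

The powers of $2$ lie in $\NN$ but not in $\NN'$. Choose complex numbers $c_1,c_2,c_4,\dots$, all but finitely many zero, such that the linear function
\[
\ell(f)\ =\ \Im\,{\sum}_{j\geq0}\,c_{2^j}\,G(2^j)
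\]
vanishes on $K$. By lemma \ref{fredholm}, this imposes only finitely many real linear conditions, and none at all if $N$ is large. Note that $\ell$ is continuous on each $\T_\sigma$.

We claim that $A(\ker\ell)$ is weak$^*$ closed. Suppose that $f_k\in\ker\ell$, and that the $Af_k$ are bounded in $\Y_\alpha$ and converge pointwise to $v$. Since $K\subset\ker\ell$, lemma \ref{fredholm} lets us assume that $f_k\to f$ in some $\T_\sigma$. Then $\ell(f)=0$ and $Af=v$, as claimed.

If $\ell\neq0$, choose $f_0$ with $\ell(f_0)=1$. Then $Af_0\notin A(\ker\ell)$, because $K\subset\ker\ell$. By the Hahn--Banach theorem, some $(c_n)\in\mathcal B$ annihilates $A(\ker\ell)$ and takes the value $-1$ on $Af_0$. If $\ell=0$, we take $(c_n)=0$ instead. In either case, we put $c_n=0$ at the remaining elements of $\NN$, and find
\[
\Im\,{\sum}_{n\in\NN}\,c_n\,G(n)\ =\ 0\qquad\text{for all }f\in\T\,.
\]
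The double series $\sum_{m,n}b_mc_nf(mn)$ converges absolutely, by part a) of proposition \ref{sampling}. The left hand side therefore equals $\Im\sum a_nf(n)$, where the $a_n$ are the coefficients of $F=LD$. By lemma \ref{criterion}, $F$ is nice. The $c_n$ satisfy the growth condition in a) of the theorem if $r=2$, and that in b) if $r=1$. Our freedom in choosing the $c_{2^j}$ gives infinitely many independent solutions, and for large $N$ it permits $c_1=1$. This proves all three parts of theorem \ref{main}.

\section{Examples: Applications to $L$-functions}

Suppose first that for each $p\notin\E$ we are given the reciprocal $L_p(s)$ of a polynomial in $p^{-s}$, with constant term $1$, of bounded degree, and without zeros in $\Re s>0$. The coefficients of $L=\prod L_p$ and of $1/L$ are then bounded by a fixed divisor function. Thus $L$ is admissible and $b_n=O(n^\eps)$, and $F=LD$ has the Euler factor $L_p$ at every $p\notin\E$.

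\begin{cor}\label{anyeuler}
For any such factors $L_p$, and any single functional equation of real degree $d\geq3$, there exists a nonzero entire Dirichlet series which satisfies that functional equation and the Ramanujan bound, and which has the Euler factor $L_p$ at every $p\notin\E$. If the Ramanujan bound is required only in mean square, the same holds for $d>2$, and it holds with the functional equations of all primitive twists for $d>4$.
\end{cor}

The degree of the polynomials need bear no relation to $d$. Every tempered Langlands $L$-function of degree at least three therefore acquires an analytic continuation, and its predicted functional equation, when the factors at the primes in $\E$ are replaced by a suitable $D(s)$. It can equally well be given a functional equation with the wrong sign, the wrong conductor, or an irrational degree.

The series in the corollary belong to the extended Selberg class when all $\Re\mu_j\geq0$. That class has no elements of degree in $(0,1)$ or $(1,2)$ \cite{KP1,KP7}. As a by-product, its set of degrees is $\{0,1\}\cup[2,\infty)$.

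Finally we compare with automorphic $L$-functions.

\begin{cor}\label{automorphic}
Let $\pi$ be a unitary cuspidal automorphic representation of $GL(n)$ over $\Q$, of conductor $N$, with $n\geq3$. There is an infinite dimensional real affine space of entire Dirichlet series with first coefficient $1$, which have the functional equation of $L(s,\pi)$ and the Euler factors of $L(s,\pi)$ at all $p\notin\E$. Some of them vanish in $\Re s>1$, and hence are not automorphic $L$-functions. Moreover:\newline
{\rm a)} If $\pi$ is tempered at the finite places, the space can be chosen to consist of series satisfying the Ramanujan bound.\newline
{\rm b)} If $n\geq5$, it can instead be chosen so that, for every primitive $\chi$ of conductor prime to $N$, the twists by $\chi$ are entire and satisfy the functional equation of $L(s,\pi\times\chi)$.
\end{cor}

\begin{proof}
Take $L=\prod_{p\notin\E}L_p(s,\pi)$. By the Cauchy identity, the $m$-th coefficient of the Rankin--Selberg $L$-function of $\pi\times\widetilde\pi$ dominates both $|b_m|^2$ and $|b'_m|^2$ when $(m,N)=1$. That $L$-function converges for $\Re s>1$, and the local factors of $\pi$, at the finite and infinite places, have no poles in $\Re s\geq1/2$ \cite{JS}. So $L$ is admissible. The functional equations of the $L(s,\pi\times\chi)$ \cite{GJ} form a system of degree $n$, with one gamma factor for each parity of $\chi$. The function $L(s,\pi)$ is itself a solution of the form $LD$. We add to it the solutions with $c_1=0$ in theorem \ref{main}, which form a subspace of real codimension at most two.

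If $F_1\neq0$ is one of these, then $F_1(s)/L(s,\pi)\sim c\,m^{-s}$ as $\Re s\to\infty$, uniformly in $\Im s$, for some $m\geq2$ and $c\neq0$. The quotient therefore takes a nonzero real value $y$ at some point $s_0$ with $\Re s_0>1$. The series $L(s,\pi)-F_1(s)/y$ vanishes at $s_0$.
\end{proof}

\end{document}
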